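\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ceff}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\V}{\widetilde{V}}

\begin{document}

\title[Avalanches and effective conductance]{Avalanches and effective
conductance in the abelian sandpile Markov chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each step of the abelian sandpile Markov chain sets off an avalanche of
topplings. We show that in stationarity a grain dropped at $o$ makes $x$ topple
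with probability at most $(1+\log\kappa)/\kappa$, where $\kappa$ is the least
effective conductance between a path from $o$ to $x$ and an adjacent path to the
sink. The bound holds on every graph and, unlike Dhar's formula, it remains
informative on recurrent infinite graphs. We deduce that avalanches on an
infinite vertex-transitive graph are almost surely finite if and only if the
graph does not have exactly two ends. This extends a recent theorem of Bou-Rabee
for $\Z^2$ and answers a question of J\'arai and Werning for all transitive
graphs. For general recurrent graphs we show that the answer is negative. When
avalanches are finite, the chain exists in infinite volume, and its convergence
to equilibrium is described by multiplicative harmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite connected graph, with multiple edges allowed but no
loops, and fix a \emph{sink} $s\in V$. A \emph{sandpile} places a nonnegative
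number of grains on each vertex other than $s$. A vertex holding at least as
many grains as its degree may \emph{topple}, sending one grain along each
incident edge. Grains that reach the sink disappear. The sandpile chain
\cite{BTW,Dhar} drops a grain at a uniformly random vertex $o$ and then topples
until no vertex can. Its stationary distribution $\nu_G$ is uniform on the
recurrent sandpiles. The set $\Av_o$ of vertices that topple is the
\emph{avalanche}.

Jerison, Levine and Pike \cite{JLP} diagonalized this chain and bounded the
number of steps it needs to reach equilibrium. This paper concerns what happens
within one step. On a large graph, does a typical step disturb only a bounded
neighborhood of the new grain? Which features of the graph decide this?

The standard tool is Dhar's formula, which says that $x$ topples
$\Delta^{-1}(o,x)$ times on average, where $\Delta$ is the reduced Laplacian.
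Hence
\begin{equation}\label{e.dhar}
\nu_G(x\in\Av_o)\le\Delta^{-1}(o,x).
\end{equation}
When $G$ grows to a recurrent graph, the right side tends to infinity. Our first
result is a bound of a different kind. The \emph{effective conductance} between
disjoint vertex sets $B,B'$ is
\[
\Ceff(B,B')=\inf\Big\{\sum_{\{u,v\}\in E}(f(u)-f(v))^2\,:\,
f=1\text{ on }B,\ f=0\text{ on }B'\Big\}.
\]
For $o,x\ne s$ define
\begin{equation}\label{e.kappa}
\kappa(o,x)=\inf_{\gamma,\beta}\Ceff(\gamma,\beta),
\end{equation}
where $\gamma$ is a path from $o$ to $x$ and $\beta$ is a path, disjoint from
$\gamma$, from a neighbor of $\gamma$ to the sink. Some edge joins $\gamma$ to
$\beta$, so $\kappa(o,x)\ge1$. The function
\[
\psi(\kappa)=\frac{1+\log\kappa}{\kappa},\qquad\psi(\infty)=0,
\]
is decreasing on $[1,\infty]$.

\begin{theorem}\label{t.main}
On every finite connected graph with a sink,
\[
\nu_G(x\in\Av_o)\le\psi(\kappa(o,x)).
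\]
\end{theorem}

Now let $G$ be infinite, connected and locally finite. For finite
$\Lambda\subset V$, let $G_\Lambda$ be obtained by merging all vertices outside
$\Lambda$ into a sink. As $\Lambda\uparrow V$, the uniform spanning tree of
$G_\Lambda$ converges in law to the \emph{wired spanning forest} \cite{BLPS}. We
say that $G$ has the \emph{one-end property} if almost surely every tree of this
forest has one end. In that case $\nu_{G_\Lambda}$ converges weakly to a measure
$\nu$ \cite{JW}. Define $\kappa(o,x)$ by \eqref{e.kappa}, with $\beta$ now an
infinite path.

\begin{theorem}\label{t.infinite}
If $G$ has the one-end property, then
\[
\nu(\Av_o\text{ is infinite})\le\inf_{x\in V}\psi(\kappa(o,x)).
\]
\end{theorem}

J\'arai and Werning \cite[Open Question 1]{JW}, strengthening a question of
J\'arai and Lyons \cite{JL}, asked whether avalanches are almost surely finite
on every recurrent graph with the one-end property. Section~\ref{s.examples}
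shows that they are not. For vertex-transitive graphs, however, the answer is
yes, and there is a complete classification.

\begin{theorem}\label{t.transitive}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph. If
$G$ does not have exactly two ends, then avalanches are $\nu$-almost surely
finite. If $G$ has two ends, then under every subsequential limit of
$\nu_{G_\Lambda}$ as $\Lambda\uparrow V$, avalanches are infinite with positive
probability.
\end{theorem}

The same dichotomy governs the chain of \cite{JLP}, in which the sink is an
ordinary vertex of a finite graph.

\begin{theorem}\label{t.finite}
Let $G_n$ be finite connected vertex-transitive graphs that converge locally to
an infinite vertex-transitive graph $G$. The number of topplings in one step of
the stationary sandpile chain on $G_n$ is tight if and only if $G$ does not have
exactly two ends. In that case the probability that a step loses any sand tends
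to zero.
\end{theorem}

On $\Z^2$, Theorem~\ref{t.main} gives
$\nu(x\in\Av_0)=O(\log\log\|x\|/\log\|x\|)$. This is far from the lower bound
$\|x\|^{-3/4+o(1)}$ of \cite{BHJ}, and we do not determine the true rate of
decay.

\subsection{The chain in infinite volume}

Suppose $G$ has the one-end property and all avalanches are $\nu$-almost surely
finite. Then the operator $a_v$, which adds a grain at $v$ and stabilizes, is
defined almost everywhere. Let $\mu$ be a probability measure with full support
on $V\cup\{s\}$, where the symbol $s$ stands for doing nothing. The transition
operator of the sandpile chain is
\[
Pf=\mu(s)f+\sum_{v\in V}\mu(v)\,f\circ a_v .
\]
Following \cite{JLP}, call a function $h$ from $V$ to the unit circle $\T$
\emph{multiplicative harmonic} if $h(v)^{\deg(v)}=\prod_{w\sim v}h(w)$ for all
$v$. Write $\HH$ for the compact group of these functions, and put
$\lambda_h=\mu(s)+\sum_v\mu(v)h(v)$.

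\begin{theorem}\label{t.chain}
In this setting $\nu$ is stationary for $P$. For each $f\in L^2(\nu)$ there is a
finite measure $m_f$ on $\HH\setminus\{1\}$ such that
\[
\|P^tf-\nu(f)\|_2^2=\int|\lambda_h|^{2t}\,dm_f(h)\qquad\text{for all }t\in\N .
\]
In particular $P^tf\to\nu(f)$ in $L^2(\nu)$.
\end{theorem}

By Theorem~\ref{t.transitive}, this applies to every infinite vertex-transitive
graph that does not have two ends.

\subsection{Related work}

Athreya and J\'arai \cite{AJ} constructed $\nu$ on $\Z^d$ and asked whether
avalanches are finite. J\'arai and Redig \cite{JR} proved that they are when
$d\ge3$. As noted in \cite{JW}, their argument covers every transient graph with
the one-end property. The square lattice resisted much longer \cite{BHJ,HJL} and
was settled recently by Bou-Rabee \cite{BR}. We do not use his theorem, but the
case $G=\Z^2$ of Theorem~\ref{t.transitive} is due to him. Our contribution to
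the first half of that theorem is the general recurrent case, in which $G$ need
not be planar. Two-ended graphs of the form $\Z\times H$ were studied in
\cite{JL}.

The decomposition of an avalanche into waves, and the correspondence between
waves and two-component forests, are due to Ivashkevich, Ktitarev and Priezzhev
\cite{IKP}. Burning in two phases is used in \cite{JW,GJ}. Lower bounds on
avalanches by means of the last wave appear in \cite{BHJ,Hut}. We combine these
tools to compare each wave with the next one.

That comparison leads to the question of how often a long branch of one tree in
a random forest touches the other tree. In the planar scaling limit, Schramm
\cite{Sch} showed that the trunk of the uniform spanning tree avoids the dual
trunk. Section~\ref{s.contacts} is a quantitative substitute valid on all
graphs. It isolates one contact by random thinning, a device familiar from
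\cite{VV}.

Given finite avalanches, Theorem~\ref{t.chain} follows the scheme of \cite{JR},
and its formula is the analogue of the $L^2$ identity in \cite{JLP}.

\subsection{Outline}

Section~\ref{s.chain} recalls burning and waves, and bounds the toppling
probability by a count of forests. Section~\ref{s.contacts} estimates that count
and proves Theorem~\ref{t.main}. Section~\ref{s.infinite} passes to infinite
graphs and proves the remaining theorems. Section~\ref{s.examples} treats the
square lattice, percolation clusters and half-cylinders, and ends with two
questions.

\subsection{Notation}

For a vertex $v$ and a vertex set $B$, we write $e(v,B)$ for the number of edges
between them, $B^c$ for the complement of $B$, and $G[B]$ for the induced
subgraph. The number of spanning trees of a graph $H$ is $\tau(H)$, which is
zero if $H$ is disconnected. Paths are self-avoiding and may consist of a single
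vertex. The path from $u$ to $v$ in a tree $T$ is $T[u,v]$. The symbols $\PP$
and $\EE$ refer to the uniform spanning tree, or to the wired spanning forest if
the graph is infinite. On $\Z^2$, $\|\cdot\|$ is the sup norm.

\section{The Sandpile Chain}\label{s.chain}

In this section and the next, $G$ is finite and $\V=V\setminus\{s\}$. A sandpile
$\eta:\V\to\N$ is \emph{stable} if $\eta(v)<\deg(v)$ for all $v$. A nonempty set
$B\subset\V$ is \emph{forbidden} for $\eta$ if $\eta(v)<e(v,B)$ for all
$v\in B$. We use the following standard facts \cite{Dhar,HLMPPW}.
\begin{enumerate}
\item[(i)] The result of stabilizing a sandpile, and the number of times each
vertex topples, do not depend on the order of topplings.
\item[(ii)] There are $\tau(G)$ recurrent sandpiles, one in each class of
$\Z^{\V}/\Delta\Z^{\V}$, and each $a_v$ permutes them.
\item[(iii)] A stable sandpile is recurrent if and only if it has no forbidden
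set. Adding a grain or toppling an unstable vertex never creates a forbidden set
in a sandpile that has none.
\end{enumerate}

\subsection{Burning}

It is convenient to work with the \emph{deficit} $c=\deg-1-\eta$. Let $H$ be a
finite graph with a root $r$, and let $c$ be a nonnegative integer function on
the other vertices. Start a fire at $r$, and let a vertex $v$ burn as soon as
more than $c(v)$ edges join it to burnt vertices. The set that eventually burns
does not depend on the order. If everything burns, $c$ is called a \emph{parking
function} of $(H,r)$. Equivalently, every nonempty set $B\not\ni r$ contains a
vertex with $c(v)<e(v,B^c)$.

By (iii), the parking functions are the deficits of the recurrent sandpiles with
sink $r$. So there are $\tau(H)$ of them, and this remains true when $H$ is
disconnected.

Fix a set $K$ of non-root vertices. For a parking function $c$, let $W_K(c)$ be
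the set of vertices left unburnt when the vertices of $K$ are not allowed to
burn. For a spanning tree $T$, let $W_K(T)$ be the set of vertices whose path to
$r$ meets $K$. We abbreviate $W_{\{v\}}$ to $W_v$. Given $W\supset K$ with
$r\notin W$, form the graph $H_{K,W}$ by deleting the edges between
$W\setminus K$ and $W^c$ and then merging $W^c$ into the root. The next lemma is
implicit in \cite{JW}.

\begin{lemma}\label{l.burn}
Let $W\supset K$ with $r\notin W$.
\begin{enumerate}
\item[(a)] Spanning trees $T$ with $W_K(T)=W$ correspond bijectively, by
restriction, to pairs consisting of a spanning tree of $H[W^c]$ and a spanning
tree of $H_{K,W}$.
\item[(b)] Parking functions $c$ with $W_K(c)=W$ correspond bijectively to pairs
consisting of a parking function of $H[W^c]$ and a parking function of
$H_{K,W}$. The first is the restriction of $c$. The second equals $c$ on $K$ and
$c-e(\cdot,W^c)$ on $W\setminus K$.
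\end{enumerate}
In particular $W_K(c)$ and $W_K(T)$ have the same law when $c$ and $T$ are
uniform.
\end{lemma}

\begin{proof}
We have $W_K(T)=W$ exactly when $T$ restricts to a spanning tree of $H[W^c]$ and
every edge of $T$ leaving $W$ does so from a vertex of $K$. This gives (a).

We have $W_K(c)=W$ exactly when $W^c$ burns on its own and $c\ge e(\cdot,W^c)$
on $W\setminus K$. Given this, the unrestricted fire consumes $W$ if and only if
each nonempty $B\subset W$ has a vertex with $c(v)<e(v,B^c)$. For
$v\in W\setminus K$, subtract $e(v,W^c)$ from both sides. The result is the
parking condition in $H_{K,W}$, which gives (b).

Both sets therefore have $\tau(H[W^c])\,\tau(H_{K,W})$ elements.
\end{proof}

In (b) the deficit and the degree of each vertex drop by the same amount. So, in
terms of sandpiles, conditionally on $W_K=W$ and on the heights outside $W$, the
heights in $W$ have law $\nu_{H_{K,W}}$.

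\subsection{Waves}

Fix $o\in\V$. For recurrent $\eta$, put $\xi_1=\eta+\delta_o$. If $o$ is
unstable in $\xi_k$, topple it once and then topple the other vertices until all
of them are stable. Call the result $\xi_{k+1}$, and let $A_k$ be the set of
vertices toppled. We call the pair $(\eta,k)$ a \emph{wave} with \emph{support}
$A_k$. If $\xi_k$ is stable we put $A_k=\emptyset$ and stop. Thus
$\Av_o=\bigcup_kA_k$.

A vertex other than $o$ cannot topple a second time in a wave until one of its
neighbors has done so. Hence each vertex of $A_k$ topples once, and
\begin{equation}\label{e.wave}
\xi_{k+1}(v)=\begin{cases}
\xi_k(v)-e(v,A_k^c),& v\in A_k,\\
\xi_k(v)+e(v,A_k),& v\notin A_k.
\end{cases}
\end{equation}
In particular $\xi_k(o)=\deg(o)$ at the start of each wave. Let $c_k$ be the
deficit of $\xi_k$. Then $A_k$ is the set burnt in $c_k$ by a fire started at
$o$, with the sink never burning.

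\begin{lemma}[\cite{IKP}]\label{l.waves}
Let $o\in A\subset\V$. The map
\[
(\eta,k)\mapsto\big(c_k|_{A\setminus\{o\}},\ c_{k+1}|_{A^c\setminus\{s\}}\big)
\]
is a bijection from the waves with support $A$ to the pairs of parking functions
of $(G[A],o)$ and $(G[A^c],s)$.
\end{lemma}

\begin{proof}
The first entry is a parking function because $A$ burns from $o$. The second is
nonnegative because the wave has ended. Let $B\subset A^c\setminus\{s\}$ be
nonempty. By (iii), $B$ is not forbidden for $\xi_k$, so $c_k(v)<e(v,B^c)$ for
some $v\in B$. By \eqref{e.wave}, $c_{k+1}(v)<e(v,A^c\setminus B)$. So the
second entry is a parking function as well.

The pair determines $\xi_k$. Write $\xi_k=\eta+\delta_o-\Delta u$, where $u$
counts the earlier topplings. By (ii), $\xi_k$ determines $\eta$. It then
determines $u$, and hence $k=u(o)+1$. So the map is injective.

Finally, by Dhar's formula the total number of waves is
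$\tau(G)\Delta^{-1}(o,o)$. By Cramer's rule and the matrix-tree theorem, this is
the number of two-component spanning forests separating $o$ from $s$. That
number is $\sum_A\tau(G[A])\tau(G[A^c])$, so the map is onto for every $A$.
\end{proof}

\subsection{Successive waves}

Fix also $x\in\V$. Let $\FF$ be the set of spanning forests of $G$ with two
components, one containing $o$ and $x$ and the other containing $s$. For
$f\in\FF$, let $\gamma(f)$ be the path in $f$ from $o$ to $x$. A \emph{contact}
of $f$ is an edge of $G$ that joins $\gamma(f)$ to the component of $s$. Let
$N(f)$ be the number of contacts.

Dhar's formula counts all the waves containing $x$, and there are $|\FF|$ of
these. We count only those that are not immediately followed by another wave
containing $x$.

\begin{prop}\label{p.contact}
We have
\[
\nu_G(x\in\Av_o)\le\frac{\#\{f\in\FF:N(f)\ge1\}}{\tau(G)}.
\]
\end{prop}

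\begin{proof}
If $x\in\Av_o(\eta)$, then $x\in A_k\setminus A_{k+1}$ for some $k$. So it
suffices to bound the number of waves with this property.

Fix a support $A$ containing $o$ and $x$, and let
\[
K=\{v\in A:e(v,A^c)>0\}.
\]
Let $t_A$ be the number of spanning trees $T$ of $G[A]$ such that $T[o,x]$ meets
$K$. There are $t_A\,\tau(G[A^c])$ forests $f\in\FF$ that have $N(f)\ge1$ and
have $A$ as the component of $o$. By Lemma~\ref{l.waves}, it is enough to show
that at most $t_A$ parking functions $c$ of $(G[A],o)$ arise from waves with
$A_k=A$ and $x\notin A_{k+1}$.

If $o\in K$ then $t_A=\tau(G[A])$, and there is nothing to prove. Suppose
$o\notin K$. By \eqref{e.wave}, the wave leaves the heights in $A\setminus K$
unchanged. So $o$ is unstable again, and the next wave contains every vertex
that a fire from $o$ burns in $c$ without using $K$. Thus $x\notin A_{k+1}$
implies $x\in W_K(c)$. By Lemma~\ref{l.burn}, applied to $(G[A],o)$, exactly
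$t_A$ parking functions have $x\in W_K(c)$.
\end{proof}

\section{Contacts and Conductance}\label{s.contacts}

We now show that forests with a contact are rare. The reason is that the total
number of contacts is at most $\tau(G)$, while a forest with one contact tends
to have many. Write $\kappa=\kappa(o,x)$. If there is no pair $(\gamma,\beta)$
as in \eqref{e.kappa}, then no forest has a contact. So we may assume that
$\kappa<\infty$.

\begin{lemma}\label{l.first}
We have $\sum_{f\in\FF}N(f)\le\tau(G)$.
\end{lemma}

\begin{proof}
Adding a contact $e$ to $f$ gives a spanning tree $T$. In this tree
$\gamma(f)=T[o,x]$, and $e$ is the first edge of the path from $T[o,x]$ to $s$.
Hence $T$ determines the pair $(f,e)$.
\end{proof}

\begin{lemma}\label{l.isolate}
For every set $S\subset E$, the number of forests in $\FF$ with exactly one
contact in $S$ is at most $\tau(G)/\kappa$.
\end{lemma}

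\begin{proof}
Let $f$ be such a forest and put $\gamma=\gamma(f)$. Let $Y$ be the set of
vertices off $\gamma$ that are joined to $\gamma$ by an edge of $S$. Exactly one
vertex $y\in Y$ lies in the component of $s$. Let $\beta$ be the path in $f$
from $y$ to $s$. Let $F$ be the union of the paths in $f$ from $o$ to $x$ and
from $o$ to the vertices of $Y\setminus\{y\}$. Then $F$ and $\beta$ are
vertex-disjoint trees. Call $(F,\beta)$ the \emph{skeleton} of $f$.

Fix a skeleton, and let $H$ be the graph obtained from $G$ by contracting $F$ to
one vertex and $\beta$ to another. Spanning trees of $G$ containing $F\cup\beta$
correspond to spanning trees of $H$. Two-component spanning forests of $G$
containing $F$ and $\beta$ in different components correspond to spanning trees
of $H$ with these two vertices identified. By Kirchhoff's formula, the ratio of
the first count to the second is
\[
\Ceff(F,\beta)\ge\Ceff(\gamma,\beta)\ge\kappa .
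\]
So the number of forests with skeleton $(F,\beta)$ is at most $1/\kappa$ times
the number of spanning trees containing $F\cup\beta$.

It remains to show that no spanning tree $T$ contains two different skeletons
$(F,\beta)$ and $(F',\beta')$. Both would have $\gamma=T[o,x]$, and hence the
same set $Y$. Let $y,y'\in Y$ be the starting points of $\beta,\beta'$. A
skeleton inside $T$ is determined by its starting point, so $y\ne y'$.
Therefore $F$ contains $T[o,y']$ and $F'$ contains $T[o,y]$. It follows that
\[
T[o,y']\cap T[y,s]=\emptyset\qquad\text{and}\qquad
T[o,y]\cap T[y',s]=\emptyset .
\]
By the first relation, some edge of $T$ separates $\{o,y'\}$ from $\{y,s\}$.
That edge lies on both $T[o,y]$ and $T[y',s]$, which contradicts the second
relation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
For $0<t<1$ define
\[
\Phi(t)=\frac1{\tau(G)}\sum_{f\in\FF}N(f)(1-t)^{N(f)-1}.
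\]
Lemma~\ref{l.first} gives $\Phi(t)\le1$. Let $S$ contain each edge of $G$
independently with probability $t$. A forest with $N$ contacts has exactly one
of them in $S$ with probability $Nt(1-t)^{N-1}$. Averaging
Lemma~\ref{l.isolate} over $S$ therefore gives $t\Phi(t)\le1/\kappa$.

The integral of $N(1-t)^{N-1}$ over $(0,1)$ is $1$ if $N\ge1$ and $0$ if $N=0$.
By Proposition~\ref{p.contact},
\[
\nu_G(x\in\Av_o)\le\int_0^1\Phi(t)\,dt
\le\int_0^1\min\Big(1,\frac1{\kappa t}\Big)\,dt
=\frac{1+\log\kappa}{\kappa}.\qedhere
\]
\end{proof}

\section{Infinite Graphs}\label{s.infinite}

Theorem~\ref{t.main} concerns a single vertex $x$. To control the whole
avalanche, we also need to know that a wave which misses $x$ is unlikely to be
large. The next proposition supplies this, together with the known lower bound
from the last wave \cite{BHJ,Hut}.

\begin{prop}\label{p.past}
Let $G$ be finite, let $K\subset\V$, and let $\pi$ be a path in $\V$ from $o$ to
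$x$. Then
\[
\frac{\PP(W_o\not\subset K)}{\deg(o)}\le\nu_G(\Av_o\not\subset K)
\le\nu_G(x\in\Av_o)+\sum_{v\in\pi}\PP(W_v\not\subset K).
\]
\end{prop}

\begin{proof}
There are $e(o,A^c)\,\tau(G[A])\,\tau(G[A^c])$ spanning trees with $W_o=A$. By
Lemma~\ref{l.waves}, this is at most $\deg(o)$ times the number of waves with
support $A$. If $e(o,A^c)>0$, such a wave is the last of its avalanche, by
\eqref{e.wave}. So these waves belong to distinct sandpiles. Summing over
$A\not\subset K$ gives the first inequality.

If $\Av_o\not\subset K$ and $x\notin\Av_o$, then some wave has support
$A\not\subset K$ with $x\notin A$. By Lemma~\ref{l.waves}, such waves are as
numerous as the two-component forests separating $o$ from $s$ in which the
component $A$ of $o$ has these two properties. Given such a forest, add the
first edge of $\pi$ that leaves $A$, and let $v$ be the endpoint of this edge in
$A$. The result is a spanning tree with $W_v=A$. This tree and the vertex $v$
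determine the forest, which gives the second inequality.
\end{proof}

\subsection{Limits}

From now on $G$ is infinite, connected and locally finite. The avalanche
$\Av_o(\eta)$ is the set of vertices that topple in some finite sequence of
topplings of unstable vertices, starting from $\eta+\delta_o$.

Let $K\ni o$ be finite. To decide whether $\Av_o\subset K$, topple inside $K$
until $K$ is stable, and check whether any vertex outside has become unstable.
So $\{\Av_o\subset K\}$ is a cylinder event. It has the same meaning in any
graph that agrees with $G$ near $K$, and on this event the number of topplings
is bounded in terms of $K$.

Call a sequence of finite graphs $H_n$ with sinks an \emph{approximation} of $G$
if two conditions hold. Each ball of $G$ is, for large $n$, identified with a
ball of $H_n$ that avoids the sink. Under these identifications the uniform
spanning tree of $H_n$ converges in law to the wired spanning forest. The graphs
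$G_\Lambda$ along any exhaustion form an approximation.

Suppose that $G$ has the one-end property. Then each vertex has a unique
infinite path in the forest. For finite $K$, let $W_K$ be the set of vertices
whose path meets $K$. This set is finite.

Let $W\supset K$ be finite. In a one-ended forest, as in a finite tree rooted
outside $W$, we have $W_K=W$ exactly when each component of the restriction to
$W$ is joined to $W^c$ by a single edge, and that edge starts in $K$. This is a
cylinder event. Hence along any approximation the law of $W_K$ converges in
total variation. If $\phi$ is a function of the heights in $K$,
Lemma~\ref{l.burn} gives
\begin{equation}\label{e.limit}
\nu_{H_n}(\phi)\longrightarrow\EE\big[\nu_{G_{K,W_K}}(\phi)\big]=\nu(\phi).
\end{equation}
This is the construction of $\nu$ in \cite{JW}. It shows that the limit is the
same for all approximations.

\subsection{Finite avalanches}

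\begin{proof}[Proof of Theorem~\ref{t.infinite}]
Exhaust $V$ by finite sets $\Lambda$ whose complements have no finite
components. A path $\beta$ to the sink of $G_\Lambda$ can be continued through
$\Lambda^c$ to an infinite path of $G$. A function on $G_\Lambda$ that vanishes
at the sink extends by zero to $G$, with the same energy. So the value of
$\kappa(o,x)$ in $G_\Lambda$ is at least its value in $G$.

Fix $x$, a path $\pi$ from $o$ to $x$, and a finite set $K\ni o$. Apply
Theorem~\ref{t.main} and Proposition~\ref{p.past} in $G_\Lambda$, and let
$\Lambda\uparrow V$. This gives
\[
\nu(\Av_o\not\subset K)\le\psi(\kappa(o,x))
+\sum_{v\in\pi}\PP(W_v\not\subset K).
\]
Each $W_v$ is almost surely finite, so the sum tends to zero as $K\uparrow V$.
\end{proof}

\begin{remark}\label{r.transient}
If $G$ is transient, we can use \eqref{e.dhar} in place of
Theorem~\ref{t.main}. The same proof then bounds the probability of an infinite
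avalanche by the infimum over $x$ of the Green function between $o$ and $x$.
That infimum is zero, which recovers the theorem of J\'arai and Redig.
\end{remark}

\begin{remark}\label{r.topple}
The event $\{x\in\Av_o\}$ is an increasing union of cylinder events, each of
which implies that $x$ topples in $G_\Lambda$ for large $\Lambda$. Hence
$\nu(x\in\Av_o)\le\psi(\kappa(o,x))$ in infinite volume too.
\end{remark}

\subsection{Transitive graphs}

Suppose that $S_1,\dots,S_m$ are connected subgraphs, each meeting both $\gamma$
and $\beta$, and that no edge belongs to more than $j$ of them. Let $|S_i|$ be
the number of edges of $S_i$. By Cauchy--Schwarz, a function equal to $1$ on
$\gamma$ and $0$ on $\beta$ has energy at least $1/|S_i|$ on $S_i$. Therefore
\begin{equation}\label{e.shells}
\Ceff(\gamma,\beta)\ge\frac1j\sum_{i=1}^m\frac1{|S_i|}.
\end{equation}

\begin{lemma}\label{l.rough}
If $G$ has bounded degree and is roughly isometric to $\Z^2$, then there is
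$c>0$ such that $\kappa(o,x)\ge c\log d(o,x)$ for all $x\ne o$. Here $d$ is the
graph distance.
\end{lemma}

\begin{proof}
There are an integer $a\ge1$ and a map $\varphi:V\to\Z^2$ such that
\[
d(u,v)/a-a\le\|\varphi(u)-\varphi(v)\|\le a\,d(u,v)+a,
\]
and every point of $\Z^2$ lies within distance $a$ of $\varphi(V)$. The
constants $b,C,M$ below depend only on $a$ and the maximum degree.

Fix $\gamma$ and $\beta$, and let $v\in\gamma$ be adjacent to the first vertex
of $\beta$. For an integer $r\ge1$, let $U_r$ be the set of vertices $u$ such
that $\|\varphi(u)-\varphi(v)\|$ is within $2a$ of $r$. The fibers of $\varphi$
have bounded size, so $|U_r|\le Cr$. By following the square of radius $r$ about
$\varphi(v)$, we can link any two vertices of $U_r$ by a chain in $U_r$ whose
steps have length at most $b$. So the subgraph $S_r$ induced by the
$b$-neighborhood of $U_r$ is connected. After increasing $C$, it has at most
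$Cr$ edges. Also, $S_r$ and $S_{r'}$ are disjoint when $|r-r'|\ge M$.

Adjacent vertices have images at distance at most $2a$. The path $\beta$ is
infinite, and $\gamma$ has an endpoint at distance at least $d(o,x)/2$ from $v$.
So both paths meet $U_r$ whenever $r\le d(o,x)/(2a)-a$. Apply \eqref{e.shells}
with $r$ running over the multiples of $M$ in this range. This proves the claim
when $d(o,x)$ is large, and the remaining cases follow from $\kappa\ge1$.
\end{proof}

We need two published facts about an infinite, connected, locally finite,
vertex-transitive graph $G$.
\begin{enumerate}
\item[(T1)] If $G$ is recurrent, then it is roughly isometric to $\Z$ or to
$\Z^2$ \cite[Theorem 5.13]{Woess}. The first alternative holds exactly when $G$
has two ends, and every two-ended $G$ is recurrent.
\item[(T2)] If $G$ does not have two ends, then it has the one-end property. See
\cite[Section 10]{BLPS} for the recurrent case and \cite{LMS} for the transient
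case.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t.transitive}]
Suppose that $G$ does not have two ends, so that (T2) applies. If $G$ is
transient, use Remark~\ref{r.transient}. If $G$ is recurrent, then (T1) and
Lemma~\ref{l.rough} show that $\kappa(o,x)$ is unbounded. The conclusion follows
from Theorem~\ref{t.infinite}.

Now suppose that $G$ has two ends. Since $G$ is recurrent, the wired spanning
forest is a single tree \cite{BLPS}. It spans a two-ended graph, so it contains
a bi-infinite path. By transitivity, the probability $p$ that $o$ lies on such a
path is positive.

Let $K\ni o$ be finite. Consider the cylinder event that the tree contains two
paths from $o$ to $K^c$ that share only $o$. Its probability is at least $p$. In
a finite tree at most one of these paths sets out toward the sink, so the other
lies in $W_o$. By Proposition~\ref{p.past}, along any approximation,
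\begin{equation}\label{e.twoends}
\liminf_{n\to\infty}\nu_{H_n}(\Av_o\not\subset K)\ge p/\deg(o).
\end{equation}
This bound passes to any subsequential limit. Now let $K\uparrow V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.finite}]
The uniform spanning trees of $G_n$ converge locally to the wired spanning
forest of $G$ \cite[Section 7]{AL}. Indeed, any subsequential limit dominates
that forest, and both have expected degree $2$ at each vertex. Hence $G_n$,
viewed from any vertices $o_n$ whose distance to the sink tends to infinity, is
an approximation of $G$. For the uniformly chosen vertex that receives the
grain, this distance tends to infinity in probability.

If $G$ has two ends, then \eqref{e.twoends} rules out tightness. Otherwise, by
(T2) and \eqref{e.limit}, the probability that the avalanche leaves the ball of
radius $R$ converges to the corresponding probability under $\nu$. By
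Theorem~\ref{t.transitive}, this limit tends to zero as $R\to\infty$. That
proves tightness. A step can lose sand only if the grain is dropped on the sink
or the avalanche reaches a neighbor of the sink, so the last assertion follows.
\end{proof}

\subsection{Mixing}

\begin{proof}[Proof of Theorem~\ref{t.chain}]
Let $\phi$ be a cylinder function. On the cylinder event $\{\Av_v\subset K\}$,
the function $\phi\circ a_v$ agrees with a cylinder function, and this function
is the same for $G$ and for all large $G_\Lambda$. Since $a_v$ preserves
$\nu_{G_\Lambda}$, we get
\[
|\nu(\phi\circ a_v)-\nu(\phi)|\le2\|\phi\|_\infty\,\nu(\Av_v\not\subset K).
\]
Letting $K\uparrow V$ shows that $a_v$ preserves $\nu$. So $\nu$ is stationary,
and all finite compositions of the $a_v$ are defined almost everywhere.

Each such composition can be computed in a large $G_\Lambda$. Therefore the
$a_v$ commute and satisfy $a_v^{\deg(v)}=\prod_{w\sim v}a_w$. Almost every
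$\eta$ has no finite forbidden set, and so it restricts to a recurrent sandpile
on each $G_\Lambda$. By (ii), $a_v$ is injective on a set of full measure.

It follows that the maps $f\mapsto f\circ a_v$ are commuting unitary operators
on $L^2(\nu)$. Let $m_f$ be their joint spectral measure on $\T^V$ for the
vector $f-\nu(f)$. The relations above force $m_f$ to be carried by $\HH$, and
the spectral theorem gives the stated formula. Since $\mu$ has full support,
$|\lambda_h|<1$ for $h\ne1$. It remains to prove that $m_f$ has no atom at $1$.
For this it suffices to show that a function $g$ with $|g|\le1$ that is
invariant under all the $a_v$ is constant.

Let $K'$ be finite. Raising every height in $K'$ to its largest stable value is
achieved by finitely many operators $a_v$. So $g$ agrees almost everywhere with
a function of the heights outside $K'$.

Take a function $\phi$ of the heights in a finite set $K_0$, with $|\phi|\le1$,
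and put $m=\nu(\phi)$. Let $K_0\subset K\subset K'$. Let $g'$ be a cylinder
function of the heights outside $K'$, with $|g'|\le1$. In $G_\Lambda$, condition
on $W_K$ and on the heights outside it, and apply Lemma~\ref{l.burn}. Letting
$\Lambda\uparrow V$ gives
\[
|\nu((\phi-m)g')|\le\EE\big|\nu_{G_{K,W_K}}(\phi)-m\big|
+2\,\PP(W_K\not\subset K').
\]
By approximation in $L^1(\nu)$ we may replace $g'$ by $g$. Letting
$K'\uparrow V$ then removes the last term.

Put $Z=\nu_{G_{K_0,W_{K_0}}}(\phi)$. This is a bounded function of the forest,
with mean $m$. By Lemma~\ref{l.burn}(a), given $W_K=W$, the forest edges meeting
$W$ form a uniform spanning tree of $G_{K,W}$. Applying Lemma~\ref{l.burn} to
that graph and the set $K_0$, we find that
$\nu_{G_{K,W}}(\phi)=\EE[Z\mid W_K=W]$. Thus
\[
|\nu((\phi-m)g)|\le\EE\big|\EE[Z\mid W_K]-m\big| .
\]
The complement of $W_K$ is the union of the infinite components that remain when
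$K$ is deleted from the forest. So $W_K$ depends only on edges that do not meet
$K$. The wired spanning forest has trivial tail \cite[Section 8]{BLPS}, and
hence the right side tends to zero as $K\uparrow V$. Therefore $g$ is
uncorrelated with every cylinder function, and it is constant.
\end{proof}

\section{Examples}\label{s.examples}

\subsection*{Square lattice}

Let $G=\Z^2$ and $o=0$. Given $\gamma$ and $\beta$, let $v\in\gamma$ be adjacent
to the first vertex of $\beta$. For $1\le k\le\|x\|/2$, the square of radius $k$
about $v$ is a cycle of length $8k$ that meets both paths. A function taking the
values $0$ and $1$ on this cycle has energy at least $4/(8k)$ there. Hence
$\kappa(0,x)\ge\frac12\log(\|x\|/2)$, and Remark~\ref{r.topple} gives
\[
\nu(x\in\Av_0)=O\Big(\frac{\log\log\|x\|}{\log\|x\|}\Big).
\]
The same bound holds under $\nu_{G_\Lambda}$, uniformly over all finite
$\Lambda$ with connected complement.

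By Lemma~\ref{l.rough}, a bound of this order holds on every recurrent
transitive graph that does not have two ends. This includes the triangular and
hexagonal lattices, all Cayley graphs of $\Z^2$, and the slabs
$\Z^2\times\Z/n\Z$.

\subsection*{Percolation cluster}

Let $G$ be the infinite cluster of bond percolation on $\Z^2$ with parameter
$p>1/2$. We show that for almost every $G$, all avalanches are $\nu$-almost
surely finite.

A recurrent unimodular random graph almost surely has the same number of ends as
its uniform spanning tree \cite{EH}. The cluster is recurrent, unimodular and
one-ended, so it has the one-end property. By Theorem~\ref{t.infinite}, it
suffices to show that $\kappa(o,x)\to\infty$ as $\|x\|\to\infty$. We may take
$o=0$, conditioning on the origin lying in $G$.

The annulus $\{z:n<\|z-v\|\le2n\}$ is the union of four rectangles. Call it
\emph{good} if each rectangle has at least $\delta n$ edge-disjoint open
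crossings in its long direction. For small $\delta>0$, the probability that it
is not good decays exponentially in $n$ \cite[Theorem 11.1]{Kesten}. By
Borel--Cantelli, there is almost surely an $n_0$ such that every annulus with
$n\ge n_0$ and $\|v\|\le e^{\sqrt n}$ is good.

In a good annulus, take one crossing from each rectangle. Their union is
connected and meets every path that crosses the annulus. We can form
$\lfloor\delta n\rfloor$ such unions so that each edge is used at most twice,
and they have $O(n^2)$ edges in total. By \eqref{e.shells} and Cauchy--Schwarz,
a good annulus that is crossed by both $\gamma$ and $\beta$ contributes at least
a positive constant to $\Ceff(\gamma,\beta)$.

Now let $v\in\gamma$ be adjacent to the first vertex of $\beta$, and put
\[
\rho=\max(\|v\|,\|v-x\|)\ge\|x\|/2.
\]
Consider the annuli about $v$ for which $n$ is a power of $2$ between
$\max(n_0,\log^2\rho)$ and $\rho/4$. They are good and disjoint, and both paths
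cross them. Their number is of order $\log\rho$. Hence there is $c>0$ such that
$\kappa(0,x)\ge c\log\|x\|$ for all large $\|x\|$.

\subsection*{Half-cylinder}

Let $G=\N\times\Z/n\Z$ with $n\ge3$, and let $o$ lie on the first \emph{ring}
$\{0\}\times\Z/n\Z$. This graph is recurrent. We show that it has the one-end
property and that
\begin{equation}\label{e.cylinder}
\frac1n\le\nu(\Av_o\text{ is infinite})\le\psi(\max(1,c\log n)),
\end{equation}
where $c>0$ is an absolute constant. So the question of J\'arai and Werning has
a negative answer in general.

Choose a spanning path in each ring, and let $E_j$ be the event that the uniform
spanning tree contains the paths in rings $2j$ and $2j+1$. Condition on the
edges within all earlier rings, and test the edges of these two paths in order.
Each is present with conditional probability equal to its effective resistance
in the corresponding contracted and deleted graph. This is at least $1/4$, since
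one endpoint still has degree at most $4$. So infinitely many $E_j$ occur. On
$E_j$, exactly one edge of the tree joins the two rings. Hence the tree has one
end.

Let $\Lambda$ consist of the rings $0,\dots,L-1$, and put $u=L-j$ on ring $j$.
Then $\Delta u$ is the indicator of ring $0$. Add one grain to each vertex of
ring $0$ in a recurrent sandpile. By (ii), stabilization restores the original
sandpile, and the numbers of topplings are given by $u$. So if the grains are
added one at a time, at least one of the $n$ avalanches reaches ring $L-1$. Each
of them starts from a uniform recurrent sandpile. By symmetry, $\Av_o$ reaches
ring $L-1$ with probability at least $1/n$. Letting $L\to\infty$ gives the lower
bound in \eqref{e.cylinder}.

For the upper bound, take $x$ on ring $n$. Apply \eqref{e.shells} to the squares
of radius $k<n/2$ about $v$, as for the square lattice. A square that is cut off
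by the end of the cylinder remains connected. This gives
$\kappa(o,x)\ge c\log n$, and Theorem~\ref{t.infinite} completes the proof.

\subsection*{What happens when the conductance stays bounded?}

Theorem~\ref{t.infinite} does not decide whether avalanches are finite when
$\kappa(o,\cdot)$ is bounded. On the half-cylinder, the infinite avalanches come
from the ring number. This is an integer-valued function that tends to infinity
and is harmonic outside a finite set. We conclude with two questions.

\begin{enumerate}
\item[1.] Let $G$ be a recurrent graph of bounded degree with the one-end
property, whose cycle space is generated by cycles of bounded length. If
avalanches are infinite with positive probability, must $G$ carry such a
function?
\smallskip
\item[2.] On $\Z^2$, is $\nu(x\in\Av_0)$ bounded by a negative power of $\|x\|$?
\end{enumerate}

\end{document}
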